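\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\calA}{\mathcal A}
\newcommand{\calD}{\mathcal D}
\newcommand{\sfM}{\mathsf M}
\newcommand{\ind}{\mathbf 1}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}
\title{On the loss of energy in renormalized solutions of the Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the conservation of energy for the Boltzmann equation on the three-dimensional torus, for hard spheres and cutoff hard potentials, and for arbitrary data of finite mass, energy and entropy. The theory of DiPerna and Lions gives only an inequality, because approximate solutions may carry energy to infinite velocities. We prove that no initial datum forces a definite loss. There are always renormalized solutions, satisfying the usual energy and entropy inequalities, whose energy defect is arbitrarily small in any weighted $L^1$ norm in time. The same is true of the defect in the local conservation of momentum. Both laws therefore hold exactly as long as the solution is unique. The existence of an exactly conservative solution for every datum remains open. The proof adapts a monotonicity argument of Duboscq and Pinaud: the lost energy is returned to the gas through a hot reservoir, which lowers a bounded convex entropy by an amount proportional to the loss.
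\end{abstract}

\section{Introduction}

Our starting point is the theory of DiPerna and Lions \cite{DL89,DL91} for the Boltzmann equation
\be \label{boltz}
\partial_t f+v\cdot\nabla_x f=Q(f),\qquad f(0)=f_0,
\ee
where $f(t,x,v)\geq 0$ is the density of a gas in phase space and $Q$ is the collision operator. For every $f_0$ with finite mass, energy and entropy, they construct a global renormalized solution. Collisions conserve energy, so the quantity
$$
E(f(t))=\iint |v|^2 f(t,x,v)\,dxdv
$$
is formally constant. The construction yields only $E(f(t))\leq E(f_0)$. Lions and Masmoudi \cite{LM} observed that the missing energy is the trace of a nonnegative matrix-valued measure $\sfM$, which also enters the balance of momentum:
$$
\partial_t\int vf\,dv+\mathrm{div}_x\Big(\int v\otimes v\,f\,dv+\sfM\Big)=0 .
$$
Whether this defect can be removed is one of the main questions left open by the theory, see e.g. \cite{Vil,LeM}.

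In \cite{Lu,MW}, it was proved that the energy of a spatially homogeneous solution cannot decrease, for cutoff hard potentials. It can increase: in \cite{Wen,LW}, solutions with growing energy were obtained as limits in which a vanishing number of particles carries a fixed amount of energy.

In \cite{Cer}, energy conservation was established for solutions depending on one space variable, with a truncated kernel of Maxwellian type. The argument uses an interaction functional that is specific to one dimension.

In the recent preprints \cite{OAI1,OAI2}, periodic data are constructed for which the hard sphere equation has two distinct global solutions. Those of \cite{OAI2} satisfy all the local conservation laws. These data are specially designed, and the results do not concern the conservation laws for a general $f_0$.

For general large data in three dimensions, the only lower bound on the energy at a given positive time that we know of comes from the $H$-theorem. It says that $E(f(t))$ is at least the energy of the Maxwellian with the same mass, momentum and entropy as $f_0$. This leaves open the possibility that, for some datum, every solution loses a fixed fraction of its energy.

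We rule out this possibility. For hard spheres and cutoff hard potentials on the torus, for every datum $f_0$ and every locally bounded weight $\omega\geq0$, we construct a solution in the class of DiPerna, Lions and Masmoudi such that
$$
\int_0^\infty \omega(t)\big(E(f_0)-E(f(t))\big)\,dt\leq 1 .
$$
The infimum of the defect over all solutions is thus zero, and the defect vanishes on any time interval on which the solution is unique. We do not prove that the infimum is attained in general, so the problem of exact conservation is not fully solved.

The obstacle is that $f$ has no known moment of order higher than two, so nothing prevents energy from escaping to $|v|=\infty$ along an approximating sequence. Duboscq and Pinaud \cite{DP} met the same obstacle when minimizing the von Neumann entropy under a constraint of kinetic energy. They did not look for a better estimate. They introduced an artificial temperature and proved that the entropy decreases strictly when the system is heated. A limit that has lost energy can then be improved, which contradicts its optimality.

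We carry this argument over to the evolution problem \eqref{boltz}. When a solution has lost some energy, we stop it and place the missing amount in a reservoir of very fast particles. The reservoir has no mass in the limit, and the restarted function is again an exact solution. The heart of the matter is to show that the reservoir really heats the gas, although the gas has no regularity and could send the energy straight back to infinity. We show that the fast particles slow down along a cascade which stays below the profile $P|v|^{-5-\gamma}$, where $P$ is the heating power and $\gamma$ the exponent of the kernel. This pointwise bound controls what is lost during the cascade in terms of the mass, energy and entropy alone. It gives a bounded convex entropy that drops at each restart in proportion to the defect. Restarts with a sizeable defect must then occupy a small fraction of the time.

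Several ingredients have antecedents. Restarting a generalized solution after discarding its defect or turning it into heat, and selecting solutions by entropy production, are used for the Euler equations in \cite{BFH,Fei,FJL}. There the internal energy can simply be reset. For \eqref{boltz} the solution is continuous in $L^1$, and the energy has to come down from infinite velocities. The reservoir is borrowed from the homogeneous theory \cite{Wen,LW}, and the idea of delaying the collisions of the fast particles appears in \cite{Hey,BBBC}. The power law is the slowing-down spectrum of linear collision cascades \cite{Sig}, and pointwise barriers for the gain term go back to Carleman \cite{Car}, see also \cite{GPV}.

Section \ref{prelim} defines the class of solutions. Section \ref{main} contains the results and an outline of the argument, and Section \ref{proofs} the proofs. The compactness theorem that we quote and three elementary lemmas are collected in the Appendix.

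\section{Preliminaries} \label{prelim}

\paragraph{Notation.} The spatial domain is $\Omega=(\R/\mathbb Z)^3$, and $L^1$ stands for $L^1(\Omega\times\R^3)$. For a nonnegative $F\in L^1$, we set
$$
\rho[F]=\int F\,dv,\qquad E(F)=\iint |v|^2F\,dxdv,\qquad H(F)=\iint F\log F\,dxdv .
$$
We write $d\sigma$ for the uniform probability measure on $\mathbb S^2$.

\paragraph{The collision operator.} Fix $\gamma\in(0,1]$ and an even measurable function $b$ on $[-1,1]$ such that
$$
0<b_-\leq b\leq b_+<\infty,\qquad \frac12\int_{-1}^1 b(s)\,ds=1 .
$$
Evenness is no restriction since $Q$ depends only on the even part of $b$. The normalization is obtained by multiplying $f$ by a constant. Hard spheres correspond to $\gamma=1$ and $b=1$. Let
$$
v'=\frac{v+v_*}{2}+\frac{|v-v_*|}{2}\sigma,\qquad v_*'=v+v_*-v',\qquad \cos\theta=\frac{v-v_*}{|v-v_*|}\cdot\sigma ,
$$
and let $f_*,f',f'_*$ be the values of $f$ at $v_*,v',v'_*$. Given a nonnegative function $\Phi$, define
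\begin{align*}
Q^+_\Phi(f)&=\iint \Phi(|v-v_*|)\,b(\cos\theta)\,f'f_*'\,d\sigma dv_*,\qquad \nu_\Phi[f]=\int\Phi(|v-v_*|)f_*\,dv_*,\\
d_\Phi[f]&=\iint \Phi(|v-v_*|)\,b(\cos\theta)\,(f'f'_*-ff_*)\log\frac{f'f'_*}{ff_*}\,d\sigma dv_*\ \geq 0,
\end{align*}
and $Q_\Phi(f)=Q^+_\Phi(f)-\nu_\Phi[f]f$. The index is omitted when $\Phi(s)=s^\gamma$, which is the case of \eqref{boltz}.

The average of a function $\psi$ over the outcomes of a collision between two velocities $w\neq u$ is
$$
\langle\psi\rangle_{w,u}=\int\psi\Big(\frac{w+u}{2}+\frac{|w-u|}{2}\sigma\Big)\,b\Big(\frac{w-u}{|w-u|}\cdot\sigma\Big)d\sigma .
$$
It is symmetric in $(w,u)$. Let $\Gamma_u[g]$ be the distribution of the two outgoing particles when a population $g$ hits a target of velocity $u$, that is
\be \label{dual}
\int\Gamma_u[g]\,\psi\,dv=2\int g(w)\langle\psi\rangle_{w,u}\,dw .
\ee
The Carleman representation of this operator is
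\be \label{carl}
\Gamma_u[g](v)=\frac{2}{\pi|v-u|}\int_{v+(v-u)^\perp}\frac{g(w)}{|w-u|}\,b\Big(2\frac{|v-u|^2}{|w-u|^2}-1\Big)\,d\Sigma(w),
\ee
where $d\Sigma$ is the area measure. To obtain it, write the uniform law on the sphere of diameter $[u,w]$ as $\delta\big((v-u)\cdot(v-w)\big)dv/(\pi|w-u|)$ and integrate in $w$. On the plane in \eqref{carl} we have $|w-u|\geq|v-u|$. The weak form of the gain term and the symmetry in $(w,u)$ give
\be \label{gain}
Q^+_\Phi(f)(v)=\int f(u)\,\Gamma_u\big[\Phi(|\cdot-u|)\,f\,\ind_{|\cdot|>|u|}\big](v)\,du .
\ee

\paragraph{The constraints.} Fix a mass $m_0>0$, an energy $e_0>0$ and an entropy bound $h_0\in\R$. The set of data and the energy defect are
$$
\calD=\Big\{F\geq 0:\ \iint F\,dxdv=m_0,\ E(F)\leq e_0,\ H(F)\leq h_0\Big\},\qquad \Delta(F)=e_0-E(F).
$$
For $F\in\calD$, the admissible set $\calA(F)$ consists of the nonnegative functions $f\in C([0,\infty);L^1)$ with $f(0)=F$ that have the following three properties.
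\begin{itemize}
\item[(a)] The functions $Q^+(f)/(1+f)$ and $\nu[f]f/(1+f)$ are locally integrable, and in the sense of distributions
$$
(\partial_t+v\cdot\nabla_x)\log(1+f)=\frac{Q(f)}{1+f}.
$$
\item[(b)] For all $t\geq0$,
$$
E(f(t))\leq e_0,\qquad H(f(t))+\frac14\int_0^t\!\!\iint d[f]\,dxdvds\leq H(F).
$$
\item[(c)] There is a bounded weakly-$*$ measurable family $\sfM(t)$ of measures on $\Omega$, with values in the nonnegative symmetric matrices, such that
$$
\partial_t\rho[f]+\mathrm{div}_x\!\int vf\,dv=0,\qquad \partial_t\!\int vf\,dv+\mathrm{div}_x\Big(\int v\otimes v\,f\,dv+\sfM\Big)=0,
$$
and $\mathrm{tr}\,\sfM(t)(\Omega)=\Delta(f(t))$ for almost every $t$.
\end{itemize}
When $e_0=E(F)$, these are the solutions of \cite{DL89,DL91} with the additional information of \cite{LM}.

\begin{remark} \label{glue}
If $f\in\calA(F)$ and $t_0\geq0$, then $f(t_0)\in\calD$. For any $\tilde f\in\calA(f(t_0))$, the function equal to $f$ on $[0,t_0]$ and to $\tilde f(\cdot-t_0)$ afterwards belongs to $\calA(F)$. Indeed, the equations hold across $t_0$ by continuity in $L^1$ and the energy bound, and the entropy inequalities add up. The same applies to a locally finite sequence of junctions.
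\end{remark}

\begin{remark} \label{usc}
For $f\in\calA(F)$, the function $t\mapsto\Delta(f(t))$ is upper semicontinuous, by Fatou's lemma.
\end{remark}

Unless stated otherwise, constants depend only on $\gamma$, $b$, $m_0$, $e_0$ and $h_0$. The letters $c$ and $C$ denote such constants, and their values may change.

\section{Main result} \label{main}

Any nonzero $f_0\geq0$ with finite mass, energy and entropy belongs to $\calD$ for a suitable choice of the parameters, with $e_0=E(f_0)$. This is the case we have in mind.

\begin{theorem} \label{thmain}
Let $f_0\in\calD$, and let $\omega:[0,\infty)\to[0,\infty)$ be measurable and locally bounded. Then there is a solution $f\in\calA(f_0)$ such that
$$
\int_0^\infty\omega(t)\big(e_0-E(f(t))\big)\,dt=\int_0^\infty\omega(t)\,\mathrm{tr}\,\sfM(t)(\Omega)\,dt\leq 1 .
$$
\end{theorem}

For instance, $\omega(t)=e^{t}/\eps$ gives a defect that is at most $\eps$ in $L^1(0,\infty)$ and decays exponentially in the mean. Applying the theorem with $\omega=k\ind_{[0,T]}$ for all integers $k$, we obtain the following alternative.

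\begin{corollary}
Let $e_0=E(f_0)$ and $T>0$. Either the elements of $\calA(f_0)$ have infinitely many distinct restrictions to $[0,T]$, or one of them satisfies $E(f(t))=E(f_0)$ and $\sfM(t)=0$ for almost every $t\leq T$. In particular, a solution that is unique on $[0,T]$ conserves energy, and conserves momentum locally, on that interval.
\end{corollary}

The solutions of Theorem \ref{thmain} depend on $\omega$. Our second result concerns a selection that does not, namely the one given by maximal entropy production.

\begin{theorem} \label{thselect}
Let $f_0\in\calD$. The minimization problem
\be \label{minpb}
\min_{f\in\calA(f_0)}\ \int_0^\infty e^{-t}H(f(t))\,dt
\ee
has a solution. For every minimizer $f$ and every $\eps>0$, the set $\{t\geq0:\ E(f(t))\leq e_0-\eps\}$ has finite measure. In particular, $\int_t^{t+1}E(f(s))\,ds\to e_0$ as $t\to\infty$.
\end{theorem}

Let us make clear what these statements leave aside. The energy is lower semicontinuous but not known to be continuous on $\calA(f_0)$, so a limit of solutions with vanishing defects could still have a defect. The energy of our solutions never exceeds $e_0$, but we do not claim that it is monotone in time. We obtain neither a local balance of energy nor the temperature of the limiting Maxwellian. Finally, the proof needs $\gamma>0$, since otherwise the barrier used below has infinite energy at large velocities.

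\paragraph{Outline of the proof.} Both theorems rest on the fact that a state with a defect can be continued in a way that lowers an entropy. For $P\geq1$, which plays the role of a heating power, set
$$
G(v)=|v|^{-5-\gamma}\big(1+|v|^{-1/4}\big),\qquad R=P^{1/6},
$$
and define
$$
S_P(F)=-\int_\Omega\int_{|v|\geq R}\min(F,PG)\,|v|^2\,dvdx .
$$
The functional $S_P$ is convex, is unchanged by free transport, and satisfies
\be \label{Sbound}
-e_0\leq S_P(F)\leq0,\qquad F\in\calD .
\ee
The main step, proved in Section \ref{proofmono}, is the following monotonicity property.

\begin{theorem} \label{thmono}
There are positive constants $P_0,\beta,c_1,C_1$ such that, for every $F\in\calD$ and every $P\geq P_0$, some $f\in\calA(F)$ satisfies
\be \label{mono}
S_P(f(t))\leq S_P(F)-c_1\Delta(F)+C_1\frac{Pt}{\log P},\qquad t\geq\frac\beta P .
\ee
\end{theorem}

The gain $c_1\Delta(F)$ is collected in a time $\beta/P$, hence at a rate of order $P$, while the error accumulates at the slower rate $P/\log P$. In Section \ref{proofmain}, we restart the solution each time its defect reaches a threshold. In view of \eqref{Sbound}, the heating can be switched on only during a small fraction of the time, and Theorem \ref{thmain} follows.

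Only collisions can change $S_P$, so a definite change of $S_P$ requires a definite production of entropy. This gives the corresponding statement for the Boltzmann entropy, which is proved in Section \ref{proofH}.

\begin{theorem} \label{thH}
For every $\eps>0$ there is $\chi>0$ such that, for every $F\in\calD$ with $\Delta(F)\geq\eps$, some $f\in\calA(F)$ satisfies $H(f(t))\leq H(F)-\chi$ for all $t\geq1$.
\end{theorem}

Theorem \ref{thselect} follows in Section \ref{proofselect} by comparing a minimizer with these continuations.

\section{Proofs} \label{proofs}

\subsection{Proof of Theorem \ref{thmain}} \label{proofmain}

We first treat a unit interval of time.

\begin{lemma} \label{unit}
For every $F\in\calD$ and $\eps>0$, there is $f\in\calA(F)$ such that the set $\{t\in[0,1]:\ \Delta(f(t))\geq\eps\}$ has measure at most $\eps$.
\end{lemma}

\begin{proof}
Let $P\geq P_0$ and $\tau=\beta/P$. Set $t_0=0$, and let $f^0$ be the solution given by Theorem \ref{thmono} for the datum $F$. Suppose that $t_k$ is defined, together with a solution $f^k$ on $[t_k,\infty)$. By Remark \ref{usc}, the set
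$$
\{t:\ t_k+\tau\leq t\leq1,\ \Delta(f^k(t))\geq\eps\}
$$
is closed. If it is empty, we stop and set $J=k$. Otherwise, let $t_{k+1}$ be its smallest element, and let $f^{k+1}$ be the solution given by Theorem \ref{thmono} that starts from $f^k(t_{k+1})$ at time $t_{k+1}$. The process stops since $t_{k+1}\geq t_k+\tau$.

Let $f$ be equal to $f^k$ on $[t_k,t_{k+1}]$ for $k<J$, and to $f^J$ after $t_J$. Then $f\in\calA(F)$ by Remark \ref{glue}, and by construction
\be \label{cover}
\{t\in[0,1]:\ \Delta(f(t))\geq\eps\}\subset\bigcup_{k=0}^J[t_k,t_k+\tau].
\ee
If $J\geq1$, we add the inequalities \eqref{mono} on the intervals $[t_k,t_{k+1}]$. Since $\Delta(f(t_k))\geq\eps$ for $k\geq1$, we find with \eqref{Sbound}
$$
-e_0\leq S_P(f(t_J))\leq-c_1\eps(J-1)+C_1\frac{P}{\log P}.
$$
In all cases, the measure of the right-hand side of \eqref{cover} is therefore at most
$$
(J+1)\tau\leq\frac\beta P\Big(2+\frac{e_0}{c_1\eps}\Big)+\frac{\beta C_1}{c_1\eps\log P},
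$$
which is less than $\eps$ when $P$ is large.
\end{proof}

The solution of Lemma \ref{unit} satisfies $\int_0^1\Delta(f(t))\,dt\leq(1+e_0)\eps$. For each integer $j\geq0$, choose $\eps_j>0$ with
$$
(1+e_0)\,\eps_j\sup_{[j,j+1]}\omega\leq2^{-j-1}.
$$
Starting from $f_0$, we apply the lemma successively on the intervals $[j,j+1]$, with the datum $f(j)$ and the parameter $\eps_j$. The resulting function belongs to $\calA(f_0)$ by Remark \ref{glue}, and $\int_0^\infty\omega(t)\Delta(f(t))\,dt\leq1$. The statement about $\sfM$ follows from property (c). \qed

\subsection{Proof of Theorem \ref{thselect}} \label{proofselect}

The set $\calA(f_0)$ is not empty, by Theorem \ref{thmono}. On $\calD$, the entropy $H$ is bounded and weakly lower semicontinuous, see Lemma \ref{lement}. Lemma \ref{lemcomp} (iii) and Fatou's lemma then show that \eqref{minpb} has a minimizer.

Let $f$ be any minimizer, and set
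$$
V(t)=\int_0^\infty e^{-s}H(f(t+s))\,ds .
$$
This function is bounded and Lipschitz, and $V'(t)=V(t)-H(f(t))$ almost everywhere. By Remark \ref{glue} and the minimality of $f$,
$$
V(t)\leq\int_0^\infty e^{-s}H(\tilde f(s))\,ds\qquad\text{for all }\tilde f\in\calA(f(t)).
$$
The right-hand side is at most $H(f(t))$, by property (b). When $\Delta(f(t))\geq\eps$, Theorem \ref{thH} provides $\tilde f$ for which it is at most $H(f(t))-e^{-1}\chi$. Hence
$$
V'(t)\leq-e^{-1}\chi\,\ind_{\Delta(f(t))\geq\eps}\qquad\text{for almost every }t .
$$
As $V$ is bounded, the set $\{t:\ \Delta(f(t))\geq\eps\}$ has finite measure. The last assertion follows because $0\leq\Delta\leq e_0$. \qed

\subsection{Proof of Theorem \ref{thmono}} \label{proofmono}

We proceed in five steps:
\begin{enumerate}
\item Definition of the reservoir and of the approximate problem.
\item A differential inequality for the truncation $\min(f,PG)$.
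\item An upper bound on the energy lost in the cascade.
\item A lower bound on the energy supplied by the reservoir.
\item Passage to the limit.
\end{enumerate}
We take $P_0\geq R_0^6$, where $R_0\geq16$ is the constant of Lemma \ref{lembar}, so that $R\geq R_0$. The datum $F$ and the power $P$ are fixed. The integer $n$ is assumed to be large, depending on them.

\paragraph{Step 1: The approximate problem.} We place the missing energy in a shell of fast particles:
$$
F_n=F+r_n,\qquad r_n(v)=\frac{5}{844\pi}\,\frac{\Delta(F)}{n^5}\,\ind_{2n\leq|v|\leq3n}.
$$
The numerical factor is chosen so that $E(r_n)=\Delta(F)$, hence $E(F_n)=e_0$. Moreover $r_n\to0$ in $L^1$. Since $r_n\leq1$ and $(y+z)\log(y+z)\leq y\log y+z\log z+(y+z)\log2$, we have
$$
H(F_n)\leq H(F)+\log2\int_\Omega\int_{|v|\geq2n}F_n\,dvdx\leq H(F)+\frac{e_0}{4n^2}.
$$

With the true kernel, these particles would collide at once. We make them release their energy at a finite rate by setting
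$$
\kappa=\frac{P}{2e_0},\qquad \Phi_n(s)=\begin{cases}s^\gamma&\text{if }s<n,\\ \kappa&\text{if }s\geq n.\end{cases}
$$
For $n^\gamma\geq\kappa$ we have $\Phi_n(s)\leq s^\gamma$. Let $f_n$ be the solution, given by Lemma \ref{lemcomp} (i), of
\be \label{approx}
(\partial_t+v\cdot\nabla_x)f_n=a\,Q_{\Phi_n}(f_n),\qquad a=\frac{1}{1+\rho[f_n]/n},\qquad f_n(0)=F_n .
\ee
We abbreviate $\rho=\rho[f_n]$ and $\nu=\nu_{\Phi_n}[f_n]$. At all times, $f_n$ has mass in $[m_0,2m_0]$, energy $e_0$, and entropy at most $h_0+1$. By Lemma \ref{lement},
\be \label{equi}
\int_{\rho>\Lambda}\rho\,dx\leq\frac{C}{\log\Lambda},\qquad\Lambda\geq2 .
\ee
The part of the reservoir that has not yet collided is
$$
r(t,x,w)=r_n(w)\,e^{-y(t,x,w)},\qquad y(t,x,w)=\int_0^t(a\nu)(s,x-(t-s)w,w)\,ds .
$$
Duhamel's formula for \eqref{approx} shows that $r\leq f_n$.

\paragraph{Step 2: The truncation is a supersolution.} Define
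$$
A=\{v:\ R\leq|v|\leq n/2\},\qquad g=\min(f_n,PG)\,\ind_A .
$$
The supports of $g$ and $r$ are disjoint, so $g+r\leq f_n$. For $v\in A$, we keep in the gain term only the collisions with slow targets:
$$
\mathcal L[\varphi](v)=\int_{|u|^2\leq|v|}f_n(u)\,\Gamma_u\big[\Phi_n(|\cdot-u|)\varphi\big](v)\,du .
$$
The variables $(t,x)$ are parameters here. We claim that, on $A$,
\be \label{two}
\mathcal L[g+r]\leq Q^+_{\Phi_n}(f_n)\qquad\text{and}\qquad \mathcal L[g+r]\leq\nu PG .
\ee

Let $v\in A$ and $|u|^2\leq|v|$, so that $|u|\leq|v|/4$. The velocities $w$ that enter \eqref{carl} satisfy $|w-u|\geq|v-u|$, hence $|w|\geq|v|-2|u|>|u|$. The first inequality in \eqref{two} then follows from \eqref{gain}.

For the second one, we check that
\be \label{below}
\Phi_n(|w-u|)\,(g+r)(w)\leq P|w-u|^\gamma G(w)\qquad\text{for all }w .
\ee
This is clear on the support of $g$. On the support of $r$ we have $|w-u|\geq n$ and $|w|\leq3n$, and therefore
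$$
\Phi_n(|w-u|)\,r(w)\leq\frac{5P}{1688\pi n^5}\leq\frac{P}{3^6n^5}\leq P|w-u|^\gamma G(w).
$$
By \eqref{below} and Lemma \ref{lembar},
$$
\Gamma_u\big[\Phi_n(|\cdot-u|)(g+r)\big](v)\leq P|v-u|^\gamma G(v)=\Phi_n(|v-u|)\,PG(v),
$$
where the equality holds because $|v-u|<n$. Integrating against $f_n(u)\,du$ completes the proof of \eqref{two}.

Along almost every characteristic, $f_n$ is absolutely continuous and $PG$ is constant. Thus, almost everywhere for $v\in A$,
\be \label{chain}
(\partial_t+v\cdot\nabla_x)g=\ind_{f_n<PG}\;a\,Q_{\Phi_n}(f_n).
\ee
We deduce that
\be \label{super}
(\partial_t+v\cdot\nabla_x)g\geq a\big(\mathcal L[g]-\nu g\big)+a\,\mathcal L[r] .
\ee
Where $f_n<PG$, we have $g=f_n$ and \eqref{super} follows from the first inequality in \eqref{two}. Elsewhere $g=PG$, the left-hand side vanishes, and the right-hand side is nonpositive by the second inequality in \eqref{two}.

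Integrating \eqref{super} against $|v|^2$, we obtain
\be \label{balance}
E(g(t))\geq E(g(0))+\int_0^t\big(I_+(s)-I_-(s)\big)\,ds,
\ee
where
$$
I_-=\int_\Omega a\int_A\big(\nu g-\mathcal L[g]\big)|v|^2\,dvdx,\qquad I_+=\int_\Omega a\int_A\mathcal L[r]\,|v|^2\,dvdx\ \geq0 .
$$

\paragraph{Step 3: The loss in the cascade.} We prove that, at all times,
\be \label{loss}
I_-\leq C_1\frac{P}{\log P}.
\ee
Let $\psi_u(v)=|v|^2\,\ind_{v\in A}\,\ind_{|v|\geq|u|^2}$. By \eqref{dual},
$$
\int_A\big(\nu g-\mathcal L[g]\big)|v|^2dv=\iint f_n(u)\,g(w)\,\Phi_n(|w-u|)\,\ell(w,u)\,dwdu,
$$
with $\ell(w,u)=|w|^2-2\langle\psi_u\rangle_{w,u}$. We claim that, for all $w\in A$ and $u\in\R^3$,
\be \label{ell}
\Phi_n(|w-u|)\,\ell(w,u)\leq C\big(R^4|w|^{\gamma-2}+|u|^2|w|^2\big).
\ee

If $|u|^2>|w|$, then $\Phi_n(|w-u|)\leq(|w|+|u|)^\gamma\leq2|u|^2$ and $\ell\leq|w|^2$, which gives \eqref{ell}.

Suppose now that $|u|^2\leq|w|$. By Lemma \ref{lemlaw},
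$$
\ell(w,u)\leq2\big\langle|v|^2-\psi_u\big\rangle_{w,u},
$$
and the outgoing energy $|v|^2$ has a density bounded by $2b_+|w|^{-2}$ on $[0,|w|^2+|u|^2]$. The function $|v|^2-\psi_u$ vanishes unless $|v|^2<\max(R^2,|u|^4)$ or $|v|^2>n^2/4\geq|w|^2$. Consequently,
$$
\ell(w,u)\leq C\,\frac{R^4+|u|^8}{|w|^2}+C|u|^2\leq C\Big(\frac{R^4}{|w|^2}+|u|^2|w|\Big).
$$
Since $\Phi_n(|w-u|)\leq2|w|^\gamma$ and $\gamma\leq1$, this proves \eqref{ell}.

We now use the two bounds $g\leq2P|w|^{-5-\gamma}$ and $g\leq f_n$. They give, at each point $(t,x)$,
$$
\int_Ag\,|w|^2\,dw\leq CPR^{-\gamma},\qquad \int_Ag\,R^4|w|^{\gamma-2}\,dw\leq C\min(P,R^3\rho).
$$
As $0<a\leq1$, it follows that
$$
I_-\leq CPR^{-\gamma}e_0+C\int_\Omega\rho\,\min(P,R^3\rho)\,dx .
$$
Recall that $R=P^{1/6}$. Splitting the last integral at $\rho=P^{1/4}$ and using \eqref{equi}, we get
$$
I_-\leq C\Big(P^{1-\gamma/6}+P^{3/4}+\frac{P}{\log P}\Big),
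$$
and \eqref{loss} follows.

\paragraph{Step 4: The supply from the reservoir.} We prove that there are constants $\beta,c_1>0$ such that
\be \label{supply}
\int_0^{\beta/P}I_+(s)\,ds\geq c_1\Delta(F).
\ee
Let $2n\leq|w|\leq3n$ and $|u|^2\leq n/4$. Then $\Phi_n(|w-u|)=\kappa$. For $n\geq4R$, we also have $\psi_u(v)=|v|^2$ whenever $n/4\leq|v|\leq n/2$. The interval $[n^2/16,n^2/4]$ is contained in $[|u|^2,|w|^2]$, where by Lemma \ref{lemlaw} the outgoing energy has density at least $b_-/(10n^2)$. Hence $\langle\psi_u\rangle_{w,u}\geq c|w|^2$. Setting $\rho_c=\int_{|u|^2\leq n/4}f_n\,du$, we obtain from \eqref{dual}
\be \label{Iplus}
I_+(t)\geq c\,\kappa\int r_n(w)|w|^2\Big(\int_\Omega a\rho_c\,e^{-y(t,x,w)}\,dx\Big)dw .
\ee

It remains to bound the inner integral from below. By \eqref{equi}, there is a constant $K$ such that $\int_{\rho>K}\rho\,dx\leq m_0/4$. Since $\int_\Omega(\rho-\rho_c)\,dx\leq4e_0/n$, we have for large $n$
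$$
\int_{\rho\leq K}a\rho_c\,dx\geq\frac{1}{1+K/n}\Big(\frac{3m_0}{4}-\frac{4e_0}{n}\Big)\geq\frac{m_0}{2}.
$$
Next, for $w$ in the shell, $\Phi_n(|w-u|)$ equals $\kappa$ if $|u|\leq n$ and is at most $n^\gamma$ otherwise. The mass of $f_n$ in $\{|u|>n\}$ is at most $e_0/n^2$. Thus, for large $n$,
$$
\int_\Omega y(t,x,w)\,dx\leq t\big(2\kappa m_0+n^{\gamma-2}e_0\big)\leq3\kappa m_0t .
$$
With $e^{-y}\geq1-y$, and $a\rho_c\leq K$ on $\{\rho\leq K\}$, we find
$$
\int_\Omega a\rho_c\,e^{-y}\,dx\geq\frac{m_0}{2}-3K\kappa m_0t\geq\frac{m_0}{4}\qquad\text{for }t\leq\frac{1}{12K\kappa}.
$$
Set $\beta=e_0/(6K)$, so that $1/(12K\kappa)=\beta/P$. Then \eqref{Iplus} gives $I_+(t)\geq c\kappa\Delta(F)$ for $t\leq\beta/P$. This proves \eqref{supply}, because $\kappa\beta/P=1/(12K)$.

\paragraph{Step 5: The limit $n\to\infty$.} Combining \eqref{balance}, \eqref{loss} and \eqref{supply}, we have for all large $n$
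\be \label{monon}
E(g(t))\geq E(g(0))+c_1\Delta(F)-C_1\frac{Pt}{\log P},\qquad t\geq\frac\beta P .
\ee
The reservoir vanishes on $A$, so $g(0)=\min(F,PG)\ind_A$, and $E(g(0))\to-S_P(F)$ by monotone convergence. Moreover $E(g(t))\leq-S_P(f_n(t))$.

By Lemma \ref{lemcomp} (ii), there is $f\in\calA(F)$ such that, along a subsequence, $f_n(t)\to f(t)$ weakly in $L^1$ for every $t$. Since $\gamma>0$, the function $|v|^2G$ is integrable on $\{|v|\geq R\}$. By dominated convergence, $S_P$ is therefore continuous on the cone of nonnegative functions in $L^1$. Being convex, it is weakly lower semicontinuous there. Hence
$$
S_P(f(t))\leq\liminf_{n\to\infty}S_P(f_n(t))\leq S_P(F)-c_1\Delta(F)+C_1\frac{Pt}{\log P}
$$
for $t\geq\beta/P$, which is \eqref{mono}. \qed

\subsection{Proof of Theorem \ref{thH}} \label{proofH}

We keep the notation of Section \ref{proofmono}. Choose $P\geq\max(P_0,\beta)$ such that $C_1\beta/\log P\leq c_1\eps/2$, and let $\tau=\beta/P\leq1$. By \eqref{monon},
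$$
E(g(\tau))-E(g(0))\geq\frac{c_1\eps}{2}.
$$
The energy of $g$ in $\{|v|>L\}$ is at most $CPL^{-\gamma}$. Choose $L\geq R$ such that this is at most $c_1\eps/4$. For $n\geq2L$, the identity \eqref{chain} yields
\be \label{inner}
\frac{c_1\eps}{4}\leq\int_0^\tau\!\!\int_\Omega\int_{R\leq|v|\leq L}\ind_{f_n<PG}\;a\,Q_{\Phi_n}(f_n)\,|v|^2\,dvdxdt .
\ee
For $X,Y\geq0$ and $\eta>0$, distinguishing whether or not $X\leq(1+\eta)Y$ shows that
$$
X-Y\leq\eta Y+\frac{(X-Y)\log(X/Y)}{\log(1+\eta)} .
$$
It follows that
$$
Q_{\Phi_n}(f_n)\leq\eta\,\nu f_n+\frac{d_{\Phi_n}[f_n]}{\log(1+\eta)} .
$$
For $|v|\leq L$ we have $\int_\Omega\nu\,dx\leq CL$. Since $f_n<PG$ on the domain of integration, the term $\eta\nu f_n$ contributes at most $C\eta LP\tau=C\eta L\beta$ to \eqref{inner}. Choose $\eta$ such that this is at most $c_1\eps/8$. Then
$$
\frac14\int_0^\tau\!\!\iint a\,d_{\Phi_n}[f_n]\,dxdvdt\geq\chi:=\frac{c_1\eps\log(1+\eta)}{32L^2}.
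$$
The numbers $P$, $L$, $\eta$ and $\chi$ depend on $\eps$, but not on $F$ or $n$. By Lemma \ref{lemcomp} (i), $H(f_n(t))\leq H(F_n)-\chi$ for $t\geq1$. The weak lower semicontinuity of $H$ gives the result for the limit $f$. \qed

\section{Appendix}

The first lemma is the compactness theorem of DiPerna and Lions \cite{DL89,DL91}. We refer to \cite[Chapter 5]{CIP} for an exposition, to \cite{BGL} for the periodic setting, and to \cite{LM} for the defect measure.

\begin{lemma} \label{lemcomp}
Let $\Phi_n$ be bounded measurable functions with $0\leq\Phi_n(s)\leq s^\gamma$, and with $\Phi_n(s)=s^\gamma$ for $s<n$. Let $F_n\geq0$ converge in $L^1$ to $F\in\calD$, with $E(F_n)=e_0$ and $\limsup H(F_n)\leq H(F)$.
\begin{itemize}
\item[(i)] Problem \eqref{approx} has a unique nonnegative solution $f_n\in C([0,\infty);L^1)$. It is absolutely continuous along almost every characteristic, conserves mass and momentum locally, and satisfies $E(f_n(t))=e_0$ and
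$$
H(f_n(t))+\frac14\int_0^t\!\!\iint a\,d_{\Phi_n}[f_n]\,dxdvds\leq H(F_n).
$$
\item[(ii)] There are a subsequence and $f\in\calA(F)$ such that $f_n(t)\to f(t)$ weakly in $L^1$ for every $t\geq0$.
\item[(iii)] The conclusion of (ii) also holds for any sequence in $\calA(F)$.
\end{itemize}
\end{lemma}

Two comments explain how this form relates to the references. First, some of them also regularize the kernel and the datum in \eqref{approx}. This makes no difference, since for fixed $n$ the equation is globally Lipschitz in $L^1$. Second, the compactness argument uses only a uniform bound on the energies $E(F_n)$, and not their convergence to $E(F)$. Their value enters through property (c) and the energy inequality, which are obtained as follows. The tensors $\int v\otimes v\,f_n\,dv$ have total trace $e_0$, and a subsequence converges weakly-$*$ in $L^\infty(0,\infty)$ with values in measures. Truncation in $v$ shows that the limit dominates $\int v\otimes v\,f\,dv$, and $\sfM$ is the difference. In (iii), the same argument is applied to $\int v\otimes v\,f_n\,dv+\sfM_n$.

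The next lemma collects standard consequences of the entropy bound.

\begin{lemma} \label{lement}
On the set of $F\geq0$ with mass in $[m_0,2m_0]$, $E(F)\leq e_0$ and $H(F)\leq h_0+1$, the entropy $H$ is bounded below and weakly lower semicontinuous in $L^1$. On this set, $\int_{\rho[F]>\Lambda}\rho[F]\,dx\leq C/\log\Lambda$ for all $\Lambda\geq2$.
\end{lemma}

\begin{proof}
Let $\mu(v)=\pi^{-3/2}e^{-|v|^2}$ and $\rho=\rho[F]$. Jensen's inequality gives $\int F\log(F/(\rho\mu))\,dv\geq0$, so that $\int\rho\log\rho\,dx\leq H(F)+E(F)+C$. Together with $\rho\log\rho\geq-1$, this proves the two bounds. The semicontinuity follows from the convexity of $H$ and the uniform integrability of the negative part of $F\log F$, which is ensured by the energy bound.
\end{proof}

The last two lemmas describe a single collision.

\begin{lemma} \label{lemlaw}
Let $|u|<|w|$. Then $2\langle|v|^2\rangle_{w,u}=|w|^2+|u|^2$. The law of $|v|^2$ under $\langle\cdot\rangle_{w,u}$ has a density $p$ supported in $[0,|w|^2+|u|^2]$, and
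$$
p\leq\frac{b_+}{|w|^2-|u|^2}\quad\text{everywhere},\qquad p\geq\frac{b_-}{|w|^2+|u|^2}\quad\text{on }[|u|^2,|w|^2].
$$
\end{lemma}

\begin{proof}
The outgoing energy is
$$
|v|^2=\frac{|w|^2+|u|^2}{2}+\frac{|w-u|}{2}\,(w+u)\cdot\sigma .
$$
The first assertion follows because $b$ is even. Under $d\sigma$, this quantity is uniformly distributed on an interval. The interval lies in $[0,|w|^2+|u|^2]$ by conservation of energy. It contains $|w|^2$ and $|u|^2$, which correspond to $\sigma=\pm(w-u)/|w-u|$. We conclude with $b_-\leq b\leq b_+$.
\end{proof}

\begin{lemma} \label{lembar}
There is $R_0\geq16$, depending only on $\gamma$ and $b$, such that for $|v|\geq R_0$ and $|u|^2\leq|v|$,
$$
\Gamma_u\big[|\cdot-u|^\gamma G\big](v)\leq|v-u|^\gamma G(v).
$$
\end{lemma}

\begin{proof}
Use $X=|v-u|^2/|w-u|^2\in(0,1]$ as a variable in \eqref{carl}. After integration over the angle in the plane, $d\Sigma=\pi|v-u|^2X^{-2}dX$. For $k\geq5$, this gives
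$$
\Gamma_u\big[|\cdot-u|^{-k}\big](v)=\lambda_k|v-u|^{-k},\qquad\lambda_k=2\int_0^1X^{(k-3)/2}\,b(2X-1)\,dX .
$$
The evenness and the normalization of $b$ imply $\lambda_5=1$. Consequently $\lambda:=\lambda_{21/4}<1$.

Let $|v|\geq16$ and $|u|^2\leq|v|$. On the plane in \eqref{carl} we have $|w-u|\geq|v-u|\geq|v|/2$, hence $|w|\geq(1-2|v|^{-1/2})|w-u|$. It follows that
$$
|w-u|^\gamma G(w)\leq\big(1+C|v|^{-1/2}\big)\big(|w-u|^{-5}+|w-u|^{-21/4}\big).
$$
We apply $\Gamma_u$ and use $|v-u|\geq(1-|v|^{-1/2})|v|$ to obtain
$$
\Gamma_u\big[|\cdot-u|^\gamma G\big](v)\leq|v-u|^\gamma\,|v|^{-5-\gamma}\big(1+C|v|^{-1/2}\big)\big(1+\lambda|v|^{-1/4}\big).
$$
Since $\lambda<1$, the product of the last two factors is at most $1+|v|^{-1/4}$ when $|v|$ is large.
\end{proof}

\end{document}
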